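\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Bt}{\widetilde{\mathbf B}}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}

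\title{A linear bound in the Gouv\^ea--Mazur conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33 (11F80, 11F85)}

\begin{document}
\begin{abstract}
The $U_p$-slopes of size at most $h$ are expected to depend only on the weight modulo $(p-1)p^{M(h)}$, with $M$ linear. In general only Wan's quadratic bound is known. For $p\geq 5$, we prove the linear bound in tame level $\Gamma_0(N)$ unless infinitely many pairs of congruent non-ordinary newforms have opposite $T_p$-eigenvalues. In level one it follows for every $p\not\equiv 11 \bmod 12$ and for $p=59$, where the original conjecture of Gouv\^ea and Mazur is false. In any level it follows for a set of primes of positive density. No regularity hypothesis is imposed on $p$.
\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$ and an integer $N$ prime to $p$. Gouv\^ea and Mazur (\cite{GM}) conjectured that the slopes $\leq h$ of $U_p$ on $S_k(\Gamma_0(Np))$ depend, once $k\geq 2h+2$, only on $k$ modulo $(p-1)p^{M(h)}$, where $M(h)=\lceil h\rceil$. Wan (\cite{Wan}) proved this for $p\geq5$ with a quadratic function $M$. Buzzard and Calegari (\cite{BuCa}) then disproved the original conjecture, for instance for $(p,N)=(59,1)$. The surviving conjecture is that $M$ can be taken to be linear (\cite[Conjecture 1.18]{LTXZ}). As in Wan's theorem, we allow the constants to depend on $p$ and $N$.

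The known linear bounds concern a single residual representation $\rhobar$. Ren (\cite{Ren}) obtained $M(h)=h+5$ when $p\geq 11$, $\rhobar$ is irreducible, and $\rhobar$ is reducible and very generic at $p$. He uses the theorem of Liu, Truong, Xiao, and Zhao (\cite{LTXZ}), which determines all the slopes in that case. No formula for the slopes is available when $\rhobar$ is irreducible at $p$, and this is the case responsible for the counterexample at $p=59$. As far as we know, Wan's exponent has not been lowered there.

In this article we prove the linear bound for every $\rhobar$ which is reducible at $p$, and for every other $\rhobar$ subject to one condition: only finitely many pairs of newforms $f,g$ lifting $\rhobar$ should satisfy $a_p(f)=-a_p(g)$. The condition can often be verified by congruences at a second prime. This settles the linear conjecture for the whole of $S_k(\Gamma_0(Np))$ when $N=1$ and $p\geq 5$ is either $59$ or not $11$ modulo $12$. It also settles it, for each $N$, at a positive density of primes. We do not reach every pair $(p,N)$; see Remark \ref{rmk:limits}.

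Here is the idea. If the slopes near $h$ move in a disc of weights much smaller than $p^{-h}$, then almost every number $\alpha$ of valuation $h$ is a $U_p$-eigenvalue somewhere in that disc. In particular both $\alpha$ and $-\alpha$ occur. We show that the two local Galois representations nearly differ by the unramified quadratic twist. Under our condition, only finitely many pairs of eigensystems in a given weight differ exactly by that twist. So many different $\alpha$ belong to nearly the same Galois representation, and we show that this is impossible. The bound is linear because each local argument loses only $O(h)$ digits of precision.

Our first local statement is a quantitative relative of the local constancy theorems of Berger (\cite{Be12}) and Chenevier (\cite{Ch}), and its proof adapts Colmez's calculation of rank one cohomology (\cite{Colmez}). The strategy of passing a local coincidence to a $p$-adic limit of weights appears in work of Calegari and Sardari (\cite{CS}) on forms with $a_p=0$.

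Section \ref{sec:slopes} contains the statements and two reductions. Section \ref{sec:local} is purely local. The global argument is in Section \ref{sec:global}, and Section \ref{sec:examples} verifies our condition in the cases listed above.

\subsection*{Notations}
Throughout, $p\geq5$ and $v(p)=1$. For an element $y$ of a normed space we put $v(y)=-\log_p\|y\|$. We write $G_p$ for $\mathrm{Gal}(\overline\Q_p/\Q_p)$ and $\ve$ for its unramified quadratic character. The cyclotomic character $\chi=\omega\langle\chi\rangle$ has Sen weight $1$.

\section{Local constancy of slopes}\label{sec:slopes}

\subsection{Statement of results}
Let $\rhobar$ be the semi-simple mod $p$ representation of an eigenform of level $\Gamma_0(N)$ and (even) weight $k_0$. Take its finite coefficient field $\F$ large enough, and put $\cO=W(\F)$. Let $(\T,\fm)$ be the factor at $\rhobar$ of the completed Hecke algebra over $\cO$ generated by the $T_\ell$, $\ell\nmid Np$, in level $\Gamma_0(N)$ and all weights.

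For $z\in\overline\Z_p$ put $\kappa_z=\omega^{k_0-1}\langle\chi\rangle^z$. An eigenform has \emph{parameter} $z$ if its Galois representation has determinant $\kappa_z$. So weight $k\equiv k_0\bmod p-1$ corresponds to $z=k-1$. Let
\[
P(z,Y)=\sum_{i\geq0} c_i(z)Y^i,\qquad c_i\in\cO\langle z\rangle,
\]
be the characteristic series of $U_p$ on the $\rhobar$-part of the overconvergent cuspforms of tame level $\Gamma_0(N)$ (\cite{CM}). We want to prove the following.
\begin{equation}\label{GM}\tag{GM}
\parbox{0.82\textwidth}{There is a constant $C$ such that $P(z,Y)$ and $P(z',Y)$ have the same slopes $\leq h$, with multiplicities, whenever $z,z'\in\Z_p$, $h\geq0$, and $v(z-z')\geq C(h+1)$.}
\end{equation}

\begin{definition}
An \emph{opposite pair} for $\rhobar$ is a pair of newforms $f,g$, possibly equal, with $a_p(f)=-a_p(g)$. They are required to have the same weight, trivial character, levels dividing $N$, and residual representation $\rhobar$.
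\end{definition}

\begin{theorem}\label{thm:main}
The property \eqref{GM} holds in each of the following cases.
\begin{enumerate}
\item $\rhobar|_{G_p}$ is reducible.
\item $\rhobar|_{G_p}$ is irreducible and $\rhobar$ has only finitely many opposite pairs.
\item $\rhobar|_{G_p}$ and $\rhobar|_{G_{\Q(\zeta_p)}}$ are irreducible, and some twist $\rhobar\otimes\omega^i$ occurs in a weight $2\leq k\leq p-1$ but has no opposite pair of that weight.
\end{enumerate}
\end{theorem}

The hypothesis in (c) can be tested by a finite computation. For the full space of cuspforms we will deduce the following.

\begin{theorem}\label{thm:full}
Suppose that one of the following holds.
\begin{enumerate}
\item $N=1$, and either $p\not\equiv11\bmod 12$ or $p=59$.
\item $N=1$, and Maeda's conjecture is true in all large weights.
\item $N$ is arbitrary, and $p$ splits completely in a certain number field depending only on $N$.
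\end{enumerate}
Then there is a constant $C=C(p,N)$ with this property: if $k,k'>h+1$ and $k\equiv k'\bmod (p-1)p^m$ with $m\geq C(h+1)$, then $U_p$ has the same slopes $\leq h$, with multiplicities, on $S_k(\Gamma_0(Np))$ and $S_{k'}(\Gamma_0(Np))$.
\end{theorem}

\subsection{Two reductions}
In this subsection and in Section \ref{subsec:proof}, `eigenform' means a finite slope overconvergent cuspidal eigenform with residual representation $\rhobar$ and parameter in $\overline\Z_p$.

\begin{lemma}\label{lem:moving}
Suppose that \eqref{GM} fails. Then there are integers $h_n,m_n\geq1$ with $m_n/h_n\to\infty$, and $z_n\in\Z_p$, such that the following holds for each $n$. For every $u\in\overline\Z_p^\times$ outside finitely many residue classes, some eigenform has $U_p$-eigenvalue $p^{h_n}u$ and parameter $z$ with $v(z-z_n)\geq m_n$.
\end{lemma}

\begin{proof}
Given $z\in\Z_p$ and integers $h,m\geq1$, scale $P(z+p^my,p^{-h}Y)$ to have Gauss norm one and reduce it to $\overline F\in\F[y,Y]$. Call $(z,h,m)$ \emph{steady} if $\overline F$ does not involve $y$. If it is not steady, then $\overline F(y,\bar u^{-1})$ is non-constant for all but finitely many $\bar u$, and Weierstrass preparation gives an eigenform as in the statement. So it suffices to prove \eqref{GM} assuming that, for some integer $C$, every triple $(z,h,Ch)$ is steady.

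Let $b\geq0$ be real and $h=\lfloor b\rfloor+1$. Put $S(b)=\min_i(v(c_i(z))-ib)$. Define $S^*(b)$ in the same way using the Gauss norms of the $c_i$ on the disc $v(z'-z)\geq Ch$. Steadiness gives $S^*(h)=S(h)$. The number $d$ of slopes $\leq h$ is $O(h)$ uniformly in $z$ (\cite{Wan}), and
\[
S^*(b)\geq S^*(h)=S(h)\geq S(b)-d .
\]
If $v(z'-z)>Ch+d$, then $v(c_i(z')-c_i(z))-ib>S(b)$ for all $i$. So the same indices attain the minimum at $z$ and $z'$, and the slope $b$ has the same multiplicity at both.
\end{proof}

The next lemma is in the spirit of \cite{CE} and \cite{PanNote}.

\begin{lemma}\label{lem:compact}
\leavevmode
\begin{enumerate}
\item There is an $e\geq1$ such that the eigensystem $\T\to\overline\Z_p$ of every eigenform maps $\fm^e$ into $p\overline\Z_p$.
\item There is a finite Galois extension $L/\Q_p$ such that $G_L$ acts trivially modulo $p$ on every $G_p$-stable lattice in the Galois representation of every eigenform.
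\end{enumerate}
\end{lemma}

\begin{proof}
The eigensystem occurs in the modular symbols of level $\Gamma_0(Np)$ with values in the dual $\mathcal D$ of the rigid analytic functions on the unit disc (\cite[Section 3]{Bel}). Since $z\in\overline\Z_p$, matrices congruent to $1$ modulo $p$ act trivially on $\mathcal D^\circ/p$, where $\mathcal D^\circ$ is the unit ball. An eigensymbol of norm one therefore reduces to an eigenvector in
\[
\mathrm{Symb}_{\Gamma_0(N)\cap\Gamma(p)}(\F_p)\otimes_{\F_p}\mathcal D^\circ/p
\]
whose annihilator among the scalars is $(p)$. On this module $T_\ell$ acts as $T_\ell\otimes\mathrm{diag}(1,\ell)$. So the $T_\ell$ act through a finite ring independent of the eigenform. This proves (a).

By (a), there is a fixed open subgroup $H\subset G_p$ on which the trace is $2$ and the determinant is $1$ modulo $p$. Modulo $p$, the matrices $\rho(g)-1$, $g\in H$, span a non-unital algebra of traceless matrices. The Cayley--Hamilton theorem gives $ab+ba=0$ in this algebra, and hence $abc=0$. So the image of $H$ has exponent $p$ and class at most two. As $H$ is topologically finitely generated, the image has bounded order, and there are only finitely many possible kernels.
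\end{proof}

\section{Approximate periods}\label{sec:local}

\subsection{Statement of results}
Fix $L$ and a sequence of integers $h=h_n\geq1$. All other objects are also sequences indexed by $n$ unless they are called fixed, and we suppress $n$. We say that $y$ is \emph{moderate} if $v(y)\geq-O(h)$, and \emph{negligible} if $v(y)/h\to\infty$. We write $y\approx y'$ if $y-y'$ is negligible. The coefficient field $E/\Q_p$ is finite, depends on $n$, and may be enlarged freely.

\begin{definition}
A \emph{refined sequence} $(\rho,\alpha)$ consists of $\rho:G_p\to\mathrm{GL}_2(\cO_E)$, with underlying space $V$, and $\alpha\in E$ of valuation $h$. We require that $\rho|_{G_L}\equiv1\bmod p$, that $\det\rho=\kappa_z^{-1}$ for some $z\in\cO_E$, that the Sen weights are $0$ and $-z$, and that $D^+_{\mathrm{cris}}(V)^{\vp=\alpha}\neq0$.
\end{definition}

By Kisin's theorem (\cite[Theorem 6.3]{Kisin}) and Lemma \ref{lem:compact}, eigenforms of slope $h$ give refined sequences. Here $\rho$ is dual to the usual representation and $\alpha$ is the $U_p$-eigenvalue.

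\begin{proposition}\label{prop:few}
There is an integer $B$, depending only on $L$, such that no $B$ refined sequences $(\rho_a,\alpha_a)$ satisfy both of the following: $\rho_a(g)\approx\rho_1(g)$ uniformly in $g\in G_p$ for each $a$, and for each $n$ the units $\alpha_a/p^h$ have distinct residues.
\end{proposition}

\begin{proposition}\label{prop:reflect}
Let $(\rho,\alpha)$ be a refined sequence such that $(\alpha/p^h)^2-1$ is a unit. Let $\tau$ be automorphisms of $E/\Q_p$ with $\tau(\alpha)=-\alpha$ and $\tau(z)\approx z$. Then, along a subsequence,
\[
\tau(\tr\rho(g))\approx\ve(g)\tr\rho(g)\qquad\text{uniformly in }g\in G_p .
\]
\end{proposition}

\subsection{Recollection of $(\vp,\Gamma)$-modules}
For a compact interval $I\subset(0,\infty)$, let $\cR^I$ be the ring of analytic functions over $E$ on the annulus $v(X)\in I$, with the supremum norm. We use the usual operators $\vp$ and $\psi$, the action of $\Gamma=\Z_p^\times$, and $t=\log(1+X)$. Fix a topological generator $\gamma$ of $\Gamma$. All intervals below are fixed.

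The representations $G_p\to\mathrm{GL}_2(\cO_E)$ which are trivial modulo $p$ on $G_L$ are the points of a fixed reduced affinoid $\cS$, because $G_L$ is topologically finitely generated. Apply the theorem of Berger and Colmez (\cite[Th\'eor\`eme 4.2.9]{BeCo}) to the family over $\cS$. It gives a fixed $r_0<1/p$ and, for $I\subset(0,r_0)$, finite projective modules over $\cO(\cS)\widehat\otimes\cR^I$. At each point these specialize to the $(\vp,\Gamma)$-module $D^I=D^I(V)$, and $\Bt^I\otimes D^I=\Bt^I\otimes V$ for the extended period ring $\Bt^I$ of the annulus.

We give $D^I$ the norm induced from $\Bt^I\otimes V$. Then $\Gamma$ and $\vp:D^I\to D^{I/p}$ are isometric. Projectivity in the family gives sections $d_1,\dotsc,d_m$ of $D^I$ and $d_1^*,\dotsc,d_m^*$ of its dual with $\sum d_i\otimes d_i^*=1$. We call the functions $\langle d_i^*,y\rangle\in\cR^I$ the \emph{coordinates} of $y$. They compute its norm up to a fixed factor. In coordinates, the projector onto $D^I$ and the operators $\vp$ and $\gamma$ are given by matrices analytic on $\cS$. These matrices are therefore bounded and Lipschitz as functions of $\rho$. We write $y(P)$ for the vector of coordinates at a point $P$ of the annulus.

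The quotient $D^I/t$ is a finite sum of Sen modules. There is a fixed $\gamma_0\neq1$ in $1+p\Z_p$, depending on $I$, which acts on it through the exponential of the Sen operator at all points of $\cS$. With $c=\chi(\gamma_0)$, a refined sequence thus satisfies
\begin{equation}\label{eq:sen}
q_i(\gamma_0)\,t^iD^I\subset t^{i+1}D^I,\qquad q_i(Y):=(Y-c^i)(Y-c^{i-z}).
\end{equation}

The crystalline period of $(\rho,\alpha)$ is a non-zero element $x$, lying in every $D^I$, with $\gamma x=x$ and $\vp x=\alpha x$ (\cite{Be02}). Scale it to have norm one on a fixed interval of the form $[r,pr]$. Since $v(\alpha)=h$, we get
\begin{equation}\label{eq:size}
v(x)=O(h)\quad\text{on every interval $[r,s]\subset(0,r_0)$ with $s\geq pr$.}
\end{equation}

\subsection{Division by $t$}
From now on fix $I=[r,s]$ with $s=p^4r$, and fix $J\subset(0,r_0)$ containing $I$ in its interior. We take $\gamma_0$ as in \eqref{eq:sen} for $J$.

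\begin{lemma}\label{lem:schwarz}
\leavevmode
\begin{enumerate}
\item If $y$ is moderate on an interval and negligible on one of its circles, then $y$ is negligible on each compact subinterval of the interior.
\item If $y\in t^MD^J$ is moderate and $M/h\to\infty$, then $y$ is negligible on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gauss valuation of a function is concave in $v(X)$, which gives (a). In (b), each coordinate has at least $M$ zeros on a fixed circle interior to $J$. The derivative of its Gauss valuation drops by at least $M$ there. So it is negligible on that circle, and (a) applies.
\end{proof}

Let $y\in D^J$ satisfy $\gamma y\approx y$. Call an integer $M$ \emph{admissible} for $y$ if $M/h\to\infty$ and $v((\gamma-1)y)/M\to\infty$. Such an $M$ exists.

\begin{lemma}\label{lem:division}
Suppose that $1\leq j\leq M$ and that $v(i-z)\leq v(j-z)$ for $1\leq i\leq M$. For $1\leq a\leq b\leq M$ with $j\notin[a,b)$, put
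\[
Q_{a,b}=\prod_{i=a}^{b-1}\frac{q_i(\gamma_0)}{q_i(1)}.
\]
Then $Q_{a,b}(t^aD^J)\subset t^bD^J$. If $M$ is admissible for $y$, then $Q_{a,b}y\approx y$.
\end{lemma}

\begin{proof}
For $i\neq j$ we have $v(i-z)\leq v(i-j)$. Hence $v(q_i(1))\leq v(i)+v(i-j)+O(1)$, and these valuations add up to $O(M)$. So $Q_{a,b}-1$ is $\gamma_0-1$ times a polynomial in $\gamma_0$ with coefficients of valuation at least $-O(M)$. Since $v((\gamma_0-1)y)\geq v((\gamma-1)y)$, the second claim follows. The first is \eqref{eq:sen}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:few}}
Take $B=2\dim_E(D^J/t)+1$, which is fixed. Fix $J'\subset(0,r_0)$ containing $J$ and $[r/p^B,s]$ in its interior. Move the period of $\rho_a$ into $D^{J'}(V_1)$ by using its coordinates as coefficients of the $d_i$. By the Lipschitz property we obtain elements $x_a$ with $\gamma x_a\approx x_a$ and $\vp x_a\approx\alpha_ax_a$. They still satisfy \eqref{eq:size} on subintervals of $J'$.

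Choose $M$ admissible for every $x_a$, and $j$ as in Lemma \ref{lem:division} for the parameter of $\rho_1$. The requirements
\[
y\in tD^J\quad\text{and}\quad Q_{1,j}y\in t^{j+1}D^J
\]
impose fewer than $B$ linear conditions. So they hold for some $y=\sum e_ax_a$ with $\max|e_a|=1$. By Lemma \ref{lem:division}, $y$ differs negligibly from an element of $t^MD^J$: take $Q_{1,j}y$ if $j=M$, and $Q_{j+1,M}Q_{1,j}y$ otherwise. By Lemma \ref{lem:schwarz}, $y$ is negligible on $[r/p^B,s]$.

Applying powers of $\vp$ gives $\sum_ae_a(\alpha_a/p^h)^lx_a\approx0$ on $I/p^B$ for $0\leq l<B$. The Vandermonde determinant is a unit. So every $e_ax_a$ is negligible on $I/p^B$, contradicting \eqref{eq:size}.\qed

\subsection{An approximate triangulation}
We want to complete the period $x$ to a moderate basis. This is impossible when $x$ is nearly divisible by $t$, but we will see that this is the only obstruction.

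\begin{lemma}\label{lem:small}
Let $y\in D^J$ be moderate, with $v(y)=O(h)$ on $I$. Suppose that $\gamma y\approx\eta y$ and $\vp y\approx\beta y$, for scalars with $v(\eta)=0$ and $v(\beta)=O(h)$. If $y(P)\approx0$ for some points $P$ with $v(P)\in I$, then $y$ differs negligibly from an element of $tD^J$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. So we may assume that each coordinate $f$ of $y$ is either negligible on $I$ or has valuation $O(h)$ there. In the second case, concavity on $J$ shows that $f$ has valuation $O(h)$ on each circle of $I$, and has $O(h)$ zeros on $I$. At least one coordinate is of this kind.

Because $\Gamma$ acts isometrically, $y$ is an approximate eigenvector of every power of $\gamma$, with uniform error. The functions $\langle gd_i^*,d_l\rangle$, $g\in\Gamma$, are uniformly bounded. So $y$ is uniformly negligible on the $\Gamma$-orbit of $P$.

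Fix $\nu\geq1$ with $v((1+X)^{p^\nu}-1)\geq1$ on $I$. The orbit contains the points $P_u=(1+P)^{1+p^\nu u}-1$ for $u\in\Z_p$, and
\[
|P_u-P_{u'}|=\delta_0|u-u'|,\qquad \delta_0=|(1+P)^{p^\nu}-1|.
\]
Let $\delta$ be the least value of $|1+P-\zeta|$ for $\zeta^{p^\nu}=1$. Then $|p^\nu|\delta\leq\delta_0\leq\delta\leq|P|$.

We claim that $y$ is negligible on the disc of radius $\delta$ about $P$, meaning the circle through $P$ if $\delta=|P|$. Assume $\delta>0$, and write a coordinate of the second kind as a unit of $\cR^I$ times a polynomial of degree $d=O(h)$. The unit has constant absolute value on the circle. Lagrange interpolation at $P_0,\dotsc,P_d$ bounds the polynomial on the disc by $(\delta/\delta_0)^d|d!|^{-1}=p^{O(h)}$ times its largest value at those points. This proves the claim.

Thus $\delta<|P|$ for large $n$, and $y$ is negligible at a zero $\zeta-1$ of $t$. Using $\Gamma$, and then $\vp y\approx\beta y$ a bounded number of times, we see that $y$ is negligible at every zero of $t$ on $J$. These zeros form a fixed finite set, so interpolation finishes the proof.
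\end{proof}

The next lemma is a form of van der Put's corona theorem (\cite{vdP}).

\begin{lemma}\label{lem:corona}
Let $f_1,\dotsc,f_m$ have norm at most one on a closed disc or annulus. Suppose that $\max_i|f_i(P)|>\delta$ at every point, where $\delta\in p^\Q$. For an annulus, suppose also that $f_1$ has Gauss norm greater than $\delta$ on every circle. Then, after enlarging $E$, there are $g_i$ of norm at most $\delta^{-2m}$ with $\sum f_ig_i=1$.
\end{lemma}

\begin{proof}
For a disc, reorder so that $\|f_1\|>\delta$. In both cases the locus $|f_1|\leq\delta$ is a finite disjoint union of closed discs $\Delta$. If it is empty, take $g_1=1/f_1$. Otherwise, by induction, $\sum_{i\geq2}f_ig_i^\Delta=1$ on each $\Delta$, with $\|g_i^\Delta\|\leq\delta^{2-2m}$.

For $i\geq2$, let $u_i$ be the sum of the principal parts of the $g_i^\Delta/f_1$ at the zeros of $f_1$. Outside the discs, $|u_i|\leq\delta^{1-2m}$. So $g_i=f_1u_i$ is analytic, has norm at most $\delta^{1-2m}$, and is congruent to $g_i^\Delta$ modulo $f_1$ on $\Delta$. Take $g_1=(1-\sum_{i\geq2}f_ig_i)/f_1$.
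\end{proof}

We identify $\wedge^2D^I=\cR^I\otimes\det V$ with $\cR^I$ using the basis of $V$.

\begin{lemma}\label{lem:basis}
Let $(\rho,\alpha)$ be a refined sequence. Along a subsequence, there are integers $0\leq j=O(h)$ and moderate $e_1,e_2\in D^I$ such that
\[
e_1\wedge e_2=1,\qquad \vp e_1\approx p^{-j}\alpha e_1,\qquad \gamma e_1\approx\chi(\gamma)^{-j}e_1 .
\]
\end{lemma}

\begin{proof}
We find a moderate $e_1\in D^J$ satisfying the last two relations, with $v(e_1(P))\leq O(h)$ uniformly for $v(P)\in I$. By concavity one of its coordinates has valuation $O(h)$ on all circles of $I$. Lemma \ref{lem:corona} then gives a moderate linear form taking the value $1$ on $e_1$, and that is the same as giving $e_2$.

If $x$ has this property along a subsequence, take $j=0$ and $e_1=x$. Otherwise Lemma \ref{lem:small} gives $x\approx x_1\in tD^J$. Choose $M$ admissible for $x_1$, and $j$ as in Lemma \ref{lem:division}. Then $x\approx Q_{1,j}x_1=t^je_1$ for some $e_1\in D^J$. By \eqref{eq:size} and Lemma \ref{lem:schwarz}(b), $j=O(h)$. So $e_1$ is moderate, has valuation $O(h)$ on $I$, and satisfies the two relations.

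Suppose that $e_1(P)\approx0$ along a subsequence. By Lemma \ref{lem:small}, $x\approx x_2\in t^{j+1}D^J$. Choose $M'\leq M$ admissible for $x_2$; then $j<M'$ for large $n$. Now $x\approx Q_{j+1,M'}x_2\in t^{M'}D^J$, which contradicts \eqref{eq:size} and Lemma \ref{lem:schwarz}(b).
\end{proof}

\subsection{Approximate cocycles}
The following is a quantitative form of the fact that a generic rank one $(\vp,\Gamma)$-module has one-dimensional $H^1$ (\cite{Colmez}).

\begin{lemma}\label{lem:cocycle}
Let $\beta=p^\nu u$, where $\nu=O(h)$ is an integer and both $u$ and $u-1$ are units. There is a linear form $\ell_\beta$ on $\cR^{[r,s/p]}$, commuting with the automorphisms of $E$ that fix $\beta$, with the following property. Let $\eta$ be a unit, and let $a\in\cR^{[r,s/p]}$ and $b\in\cR^I$ be moderate, with
\[
(\eta\gamma-1)a\approx(\beta\vp-1)b\quad\text{and}\quad\ell_\beta(a)=0 .
\]
Then some moderate $w\in\cR^I$ satisfies $a\approx(\beta\vp-1)w$ and $b\approx(\eta\gamma-1)w$ on $[r,s/p^2]$.
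\end{lemma}

\begin{proof}
Write $f=f^++f^-$ for the splitting into non-negative and negative powers of $X$. It is preserved by $\psi$.

First, $1-\beta\vp$ has a moderate inverse on the functions on any fixed closed disc $v(X)\geq r'$ with $0<r'\leq1$. Indeed, on $v(X)\geq1$ the powers $t^i$ form an orthogonal basis of eigenvectors, with eigenvalues $1-\beta p^i$ of absolute value at least one. The relation $w=f+\beta\vp(w)$ extends a solution to the given disc in a bounded number of steps. The same argument applies to $\beta^{-1}$.

Second, $\beta-\psi$ has a moderate inverse on the negative series converging for $v(X)\leq s$. For the pairing $\{f,g\}=\res(fg\,dX/(1+X))$, the operator $\psi$ is adjoint to $\vp$. So the first step gives a moderate inverse on the dual of the functions on $v(X)\geq s$. This dual consists of the negative series whose terms are bounded at $v(X)=s$. The inverse preserves convergent series, because $w=\beta^{-1}(f+\psi w)$ and $\psi$ improves convergence.

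Recall that $\psi(\beta\vp-1)=\beta-\psi$. Put
\[
w_1=(\beta-\psi)^{-1}\psi(a^-),\qquad w_2=(\beta\vp-1)^{-1}\bigl(a-(\beta\vp-1)w_1\bigr)^+,
\]
and $w=w_1+w_2$. Set $a_0=a-(\beta\vp-1)w$ and $b_0=b-(\eta\gamma-1)w$. Then $a_0^+=0$ and $\psi(a_0)=0$. Define $\ell_\beta(a)=\res(a_0\,dX)$. This construction depends only on $\beta$.

Applying $\psi$ to $(\eta\gamma-1)a_0\approx(\beta\vp-1)b_0$ gives $(\beta-\psi)b_0\approx0$ on $[pr,s]$. Hence $b_0^-\approx0$, and so $((\eta\gamma-1)a_0)^-\approx0$. For $y\in\Z_p$ put $F(y)=\{a_0,(1+X)^y\}$. We obtain
\[
F(\chi(\gamma)y)\approx\eta\chi(\gamma)^{-1}F(y)\qquad\text{uniformly in }y .
\]
We have $F(1)=\ell_\beta(a)=0$, and $F$ vanishes on $p\Z_p$ because $\psi(a_0)=0$. Since $\chi(\gamma)$ generates $\Z_p^\times$ topologically, $F$ is negligible on $\Z_p$.

The Mahler coefficients of $F(y+1)$ are the coefficients of $a_0$. So $a_0$ is negligible at $v(X)=0$ and moderate at $v(X)=s/p$. By concavity it is negligible on $[r,s/p^2]$. Finally, $(\beta\vp-1)b_0^+$ is negligible on $v(X)\geq r$, so $b_0^+\approx0$ as well.
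\end{proof}

\subsection{Proof of Proposition \ref{prop:reflect}}
Take $e_1,e_2$ and $j$ from Lemma \ref{lem:basis}. Put
\[
\alpha_1=p^{-j}\alpha,\qquad\eta_1=\chi(\gamma)^{-j},\qquad\eta_2=\eta_1^{-1}\kappa_z(\gamma)^{-1}.
\]
Since $\vp$ fixes $e_1\wedge e_2$, there are moderate $a$ and $b$ with
\[
\vp e_2\approx\alpha_1^{-1}(e_2+ae_1),\qquad\gamma e_2\approx\eta_2(e_2+be_1).
\]
The identity $\vp\gamma=\gamma\vp$ gives $(\eta\gamma-1)a\approx(\beta\vp-1)b$, where $\beta=\alpha_1^2$ and $\eta=\eta_1/\eta_2$.

Let $V^\tau$ be the space of $\tau\circ\rho$. Acting on coefficients, $\tau$ is an isometry $D^I(V)\to D^I(V^\tau)$ commuting with $\vp$ and $\gamma$. We have $\tau(\alpha_1)=-\alpha_1$ and $\tau(\eta_i)\approx\eta_i$. So in the basis $\tau e_1,\tau e_2$, the operators $-\vp$ and $\gamma$ satisfy the same approximate relations, with $(\tau a,\tau b)$ in place of $(a,b)$.

Because $\tau$ fixes $\beta$, we have $\ell_\beta(\tau a)=\tau(\ell_\beta(a))$. So there is a \emph{unit} $\lambda$ with $\ell_\beta(\lambda a-\tau a)=0$. Apply Lemma \ref{lem:cocycle} to $(\lambda a-\tau a,\lambda b-\tau b)$, and use the resulting $w$ to define
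\[
f(e_1)=\lambda\,\tau e_1,\qquad f(e_2)=\tau e_2+w\,\tau e_1 .
\]
On $I'=[r,p^2r]$, the map $f$ is moderate, has determinant $\lambda$, and satisfies $f\vp\approx-\vp f$ and $f\gamma\approx\gamma f$.

View $f$ in $\Bt^{I'}\otimes\Hom_E(V,V^\tau)$, where it is approximately $G_p$-invariant, uniformly on $G_p$. Fix a unit $\xi\in W(\F_{p^2})\subset\Bt^{I'}$ with $\vp\xi=-\xi$, so that $G_p$ acts on $\xi$ by $\ve$. Then $\vp(\xi f)\approx\xi f$. The sequence of Banach spaces
\[
0\to\Q_p\to\Bt^{[r,p^2r]}\xrightarrow{\ \vp-1\ }\Bt^{[r,pr]}\to0
\]
is exact (\cite{KL}), hence strict. So $\xi f\approx f_0$ for some $f_0\in\Hom_E(V,V^\tau)$. This $f_0$ is moderate, its determinant is a unit for large $n$, and $\tau(\rho(g))f_0\approx\ve(g)f_0\rho(g)$ uniformly in $g$. Multiply by $f_0^{-1}$ and take traces.\qed

\section{Pairs of eigensystems}\label{sec:global}

\subsection{Statement of results}
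Until Section \ref{subsec:proof}, assume that $\rhobar|_{G_p}$ is irreducible. Then $\T$ carries a Galois representation, whose specialization at a point $x$ we write as $\rho_x$. Call $x'$ a \emph{partner} of $x$ if
\begin{equation}\label{eq:partner}
\tr\rho_{x'}(g)=\ve(g)\tr\rho_x(g)\qquad(g\in G_p).
\end{equation}
Let $\cX$ be the affinoid in the generic fiber of $\T$ on which $\fm^e$ is divisible by $p$, with $e$ as in Lemma \ref{lem:compact}. Let
\[
\cY\subset\cX\times\cX\times\{v(z)\geq0\}
\]
be the closed subspace of triples $(x,x',z)$ defined by \eqref{eq:partner}, by $\det\rho_x=\kappa_z$, and by the vanishing of the determinant of the Sen operator of $\rho_x$.

\begin{proposition}\label{prop:finite}
In cases (b) and (c) of Theorem \ref{thm:main}, the fiber of $\cY$ over any $\theta\in\Z_p$ is finite.
\end{proposition}

\subsection{Recollection of completed cohomology}
Let $\Pi$ be the $\rhobar$-part of the completed cohomology of modular curves of tame level $\Gamma_0(N)$, with $p$ inverted. It is an admissible Banach representation of $\mathrm{GL}_2(\Q_p)$ with a faithful action of $\T$. Twisting by characters of the cyclotomic $\Z_p$-extension identifies $\T$ with $\T_\theta[[1+p\Z_p]]$, where $\T_\theta$ is the quotient with determinant $\kappa_\theta$. Twisting by $\omega^i$ identifies $\T$ with the Hecke algebra of $\rhobar\otimes\omega^i$.

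Fix a uniform open subgroup $K\subset\mathrm{SL}_2(\Z_p)$ and put $\Lambda=\Z_p[[K]][1/p]$. A finitely generated $\Lambda$-module has a canonical dimension, which is at most $3$. The dimension is positive if the module is infinite-dimensional over $\Q_p$, and it drops on passing to the cokernel of an injective endomorphism (see \cite{AW}). We also use the following three results.

\begin{enumerate}
\item[(C1)] $\T$ is finite over the universal deformation ring $R$ of $\rhobar|_{G_p}$. Every maximal ideal of $\T[1/p]$ has an infinite-dimensional eigenspace in $\Pi$. A point which is crystalline with Hodge--Tate weights $0$ and $k-1>0$ comes from a newform of weight $k$, trivial character, and level dividing $N$. These are consequences of Emerton's local-global compatibility (\cite{Em}); for the first, see also \cite[Section 3]{PanFM}.
\item[(C2)] The center of the enveloping algebra acts on the locally analytic vectors of $\Pi$ through analytic functions on the generic fiber of $\T$ which are determined by the Sen polynomial (\cite{DPS1}; the Hecke action on these vectors is analytic by \cite{PanNote}). So if the Sen polynomial is constant on the zero locus of a prime $\fq\subset\T[1/p]$, then $\Pi[\fq]$ has an infinitesimal character.
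\item[(C3)] The dual of an admissible Banach representation of $K$ with an infinitesimal character has dimension at most $1$ (\cite{DPS2}, which builds on \cite{AW,AW2}).
\end{enumerate}

\begin{lemma}\label{lem:dimension}
Let $\fq$ be a prime of $\T_\theta[1/p]$ whose quotient has Krull dimension $d$. Then $d\leq2$. If the Sen polynomial is constant on the zero locus of $\fq$, then $d=0$.
\end{lemma}

\begin{proof}
The central $\Z_p^\times$ acts on $\Pi[\fq]$ by a character, so the dual of $\Pi[\fq]$ is finitely generated over $\Lambda$. Let $M_\fq$ be the quotient of this dual by its torsion as a module over the domain $\T_\theta[1/p]/\fq$. By (C2) and (C3), it suffices to show that $\dim M_\fq\geq d+1$.

For $d=0$ this follows from (C1). Suppose $d>0$. The torsion is finitely generated over $\Lambda$, so it is killed by one element $b\notin\fq$. There is a prime $\fq'\supset\fq$ of dimension $d-1$ with $b\notin\fq'$. Choose $a\in\fq'\setminus\fq$. Then $a$ is injective on $M_\fq$, and $M_{\fq'}$ is a quotient of $M_\fq/aM_\fq$. So $\dim M_\fq>\dim M_{\fq'}\geq d$, by induction.
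\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}
Suppose that the fiber has a reduced irreducible component $Z$ of positive dimension. Let $A'$ be the image of $\T\widehat\otimes_\cO\T$ in $\cO(Z)$, and let $A$ be the image of the first factor. These are domains, and $A$ is a quotient of $\T_\theta$. The ring $R$ is generated by traces, so (C1) and \eqref{eq:partner} show that $A'$ is finite over $A$. Thus every $\overline\Q_p$-point of $A$ has a partner, and $A[1/p]$ has dimension $d\geq1$.

Suppose that $d=1$. The generic fiber of $A'$ is an irreducible curve (\cite[Theorem 2.3.1]{Con}) which contains $Z$. The determinant of the Sen operator vanishes on $Z$, and therefore on this whole curve. Its trace is determined by $\theta$. So the Sen polynomial is constant on the points of $A$, contradicting Lemma \ref{lem:dimension}.

Hence $d=2$. By the same lemma, $\widetilde A=A[[1+p\Z_p]]$ is then an irreducible component of $\T$, of Krull dimension $4$. Twisting preserves partners, so every $\overline\Q_p$-point of $\widetilde A$ has one.

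If $x$ comes from a newform $f$ of level dividing $N$, then a partner is locally the twist of $\rho_f$ by $\ve$. It is crystalline, with the same weights and the opposite trace of Frobenius. By (C1) it comes from a newform $g$, and $(f,g)$ is an opposite pair. Classical points are Zariski dense in $\T$ by construction, so $\widetilde A$ has infinitely many. This is a contradiction in case (b).

In case (c), twist so that $i=0$. Since $p\geq5$, the quotient of $R$ on which the determinant is trivial at $p\in\Q_p^\times$ is a power series ring in four variables over $\cO$. Its Fontaine--Laffaille quotient of weight $k$ is a power series ring in one variable, so it is cut out by three equations. These equations cut out a quotient of $\widetilde A$ of dimension at least $1$. That ring is a quotient of the global deformation ring with the Fontaine--Laffaille condition at $p$ and no ramification outside $Np$. The latter is finite over $\cO$ under the hypotheses of (c) (\cite[Section 3]{DFG}). So $\widetilde A$ has a crystalline $\overline\Q_p$-point of weight $k$. By (C1) this gives an opposite pair of weight $k$, again a contradiction.\qed

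\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}
Suppose that \eqref{GM} fails, and take $h_n$, $m_n$, $z_n$ from Lemma \ref{lem:moving}. We may assume that $z_n$ converges to some $\theta\in\Z_p$.

Let $q$ be a power of $\#\F$. There are $q-1$ roots of unity $u$ with $u^q=-u$. They have distinct residues, and $u^2-1$ is a unit. By taking $q$ large in terms of $n$, we find as many such $u$ as we like for which $p^hu$ is the eigenvalue of an eigenform with parameter $z$ satisfying $v(z-z_n)\geq m_n$. Let $\tau\in\mathrm{Gal}(\overline\Q_p/\Q_p)$ lift the $q$-Frobenius. It fixes $\cO$ and $z_n$, so $\tau(z)\approx z$, and it sends $u$ to $-u$. By Proposition \ref{prop:reflect}, the eigensystems $x$ of such forms satisfy
\begin{equation}\label{eq:near}
\tr\rho_{\tau x}(g)\approx\ve(g)\tr\rho_x(g)\qquad(g\in G_p)
\end{equation}
along a subsequence.

In particular, $\rhobar|_{G_p}$ and its twist by $\ve$ have the same semi-simplification. In case (a), this must have the form $\mu\oplus\mu\ve$. Its determinant on inertia is then an even power of $\omega$. But that determinant is $\omega^{k_0-1}$ with $k_0$ even. This proves (a).

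Now consider (b) and (c). We claim that $\cY$ is finite over a small fixed closed disc $\mathcal U$ about $\theta$. By Proposition \ref{prop:finite}, each power-bounded topological generator $\sigma$ of $\cO(\cY)$ satisfies $F(\sigma)\in(z-\theta)\cO(\cY)$ for a monic $F$ with integral coefficients. Over a small enough disc all the $F(\sigma)$ have norm less than one, and the claim follows from \cite[6.3.5]{BGR}.

Let $\sigma_1,\dotsc,\sigma_l$ generate $\fm$. By the claim, there are fixed monic polynomials $F_i\in\cO(\mathcal U)[Y]$ such that $F_i(z,\sigma_i(x))$ lies in the ideal of $\cY$ in $\cX\times\cX\times\mathcal U$. For our eigenforms and large $n$, the point $(x,\tau x,z)$ lies in this product, by Lemma \ref{lem:compact}. It satisfies the determinant and Sen equations exactly, and \eqref{eq:partner} up to a negligible error, by \eqref{eq:near}. Since $z\approx z_n$, we get
\[
F_i(z_n,\sigma_i(x))\approx0\qquad(1\leq i\leq l).
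\]
So $\sigma_i(x)$ differs negligibly from a root of $F_i(z_n,Y)$.

Carry this out for a fixed number of values of $u$ exceeding $(B-1)\prod_i\deg F_i$. Along a subsequence, $B$ of the resulting eigensystems select the same root for every $i$, so they differ negligibly from one another. Fix a basis of the Galois representation over $\T$, and use its specializations. We obtain $B$ refined sequences with $\rho_a\approx\rho_1$ and distinct residues $\alpha_a/p^h$. This contradicts Proposition \ref{prop:few}.\qed

\section{Example: the full space of cuspforms}\label{sec:examples}

We now prove Theorem \ref{thm:full}. Only finitely many $\rhobar$ occur in tame level $N$ (\cite{Joch}), and overconvergent forms of weight $k$ and slope less than $k-1$ are classical (\cite{Col}). So, by parts (a) and (b) of Theorem \ref{thm:main}, it suffices to show that there are only finitely many opposite pairs.

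\subsection{Level one}
By Hatada's congruences (\cite{Hat}), every eigenform of level one satisfies $a_p\equiv1+p\bmod24$ for $p\geq5$. An opposite pair gives $2(1+p)\equiv0\bmod24$. So there are none unless $p\equiv11\bmod12$.

For $p=59$ we work modulo $11$. The level one eigensystems modulo $11$ are twists of Eisenstein systems or of the system of $\Delta$ (\cite{Joch}). The number $59\equiv4$ has order $5$ in $\F_{11}^\times$, and $a_{59}(\Delta)\equiv5$. In weight $k$, let $\zeta\in\F_{11}$ be the fifth root of unity with $\zeta^2=4^{k-1}$.

An Eisenstein system has $a_{59}=\zeta(\xi+\xi^{-1})$ with $\xi^5=1$, so $a_{59}/\zeta\in\{2,3,7\}$. A twist of $\Delta$ has $a_{59}/\zeta=5/4^3=3$. No two elements of $\{2,3,7\}$, equal or not, add up to zero in $\F_{11}$. So there are no opposite pairs, and (a) is proved.

Maeda's conjecture asserts that Galois permutes the $d$ eigenforms in $S_k(\mathrm{SL}_2(\Z))$ through the full symmetric group. If $d\geq3$, a single opposite pair then forces $a_p(f)=0$ for every $f$ of weight $k$. For large $k$ this contradicts Serre's equidistribution theorem (\cite{Serre}). This proves (b).

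\subsection{Arbitrary level}
Fix an odd prime $\ell\nmid N$. Let $F$ be the compositum of $\Q(\zeta_\ell)$ and the fields cut out by the finitely many semi-simple mod $\ell$ representations arising in level $\Gamma_0(N)$. If $p$ splits completely in $F$, then every eigenform satisfies $a_p\equiv2$ modulo a fixed prime above $\ell$. So there are no opposite pairs. This proves (c).

\begin{remark}\label{rmk:limits}
The constant $C$ is not effective. The hypothesis of Theorem \ref{thm:main}(b) can also fail. It does so when $\rhobar$ has infinitely many lifts of level dividing $N$ with complex multiplication by a field in which $p$ is inert, since these have $a_p=0$. We do not prove the linear conjecture for such $\rhobar$, or for $p=2,3$.
\end{remark}

\end{document}
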